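\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\k}{\kappa}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bn}{\bar{\nabla}}

\begin{document}

\title[Gauss curvature flow in three-manifolds]{Gauss curvature flow of convex surfaces in Riemannian three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Firey's problem in Riemannian $3$-manifolds of variable curvature. Let $\Omega$ be a compact $3$-manifold with strictly convex boundary. We prove that the Gauss curvature flow contracts $\partial\Omega$ to a round point if and only if $\Omega$ carries a strictly convex function. When such a function exists, every closed strictly convex surface immersed in $\Omega$ contracts to a round point. This applies to all strictly convex surfaces in Cartan--Hadamard $3$-manifolds.

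The same conclusion holds, without a convex function, if the ambient sectional curvature is at least $-c\leq 0$ and the product of the principal curvatures of the initial surface is larger than $c$. This condition is sharp. Both results follow from a bound on the difference of the principal curvatures.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}
Let $(N^3,\bar g)$ be a smooth Riemannian manifold and let $M$ be a closed connected surface. An immersion $X_0:M\to N$ is \emph{strictly convex} if its principal curvatures $\k_1,\k_2$ are positive with respect to a unit normal $\nu$, which we then call outward. The Gauss curvature flow starting from $X_0$ is the family of immersions $X:M\times[0,T)\to N$ with
\begin{align}\label{flow}
\left\{\begin{aligned}\frac{\partial}{\partial t}X(x,t)&=-K(x,t)\nu(x,t),\\ X(x,0)&=X_0(x),\end{aligned}\right.
\end{align}
where $K=\k_1\k_2$ is the extrinsic Gauss curvature of $M_t=X(M,t)$. The equation is parabolic at strictly convex surfaces, so it has a unique smooth strictly convex solution on a maximal interval $[0,T)$. We say that this solution \emph{contracts to a round point} $p\in N$ if $T<\infty$, the maps $X(\cdot,t)$ converge uniformly to $p$, and for $t$ near $T$ the surfaces
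\[
(3(T-t))^{-1/3}\exp_p^{-1}(M_t)\subset T_pN
\]
are radial graphs of functions which converge to $1$ in $C^\infty(\mathbb S^2)$ as $t\to T$.

\subsection{Background}
Firey \cite{Firey} introduced \eqref{flow} in $\R^3$ as a model for the wear of stones, and conjectured that every convex surface becomes spherical. Tso \cite{Tso} proved contraction to a point. Andrews \cite{And99} proved the conjecture by showing that the maximum of $|\k_1-\k_2|$ does not increase. In higher dimensions the problem was solved by the entropy estimates of Guan and Ni \cite{GN} (see also \cite{AGN}), together with the classification of self-similar solutions by Brendle, Choi and Daskalopoulos \cite{BCD}. Recently Luo, Wei, Zhang and Zhou \cite{LWZZ} obtained round points for the $\sigma_k$-curvature flows in Euclidean space.

The other space forms are also understood. McCoy \cite{McCoy} treated strictly convex surfaces in $\mathbb S^3$. In $\mathbb H^3$ the ambient curvature creates a term of the wrong sign in the evolution of $\k_1-\k_2$. Building on Andrews and Chen \cite{AC12,AC17}, Hu, Li, Wei and Zhou \cite{HLWZ} removed this term by passing to the quantity
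\begin{equation}\label{HLWZ}
\frac{(\k_1-\k_2)^2}{(K-1)^2}F^2,
\end{equation}
where $F$ is the speed. They obtained round points for surfaces with $K>1$ under several flows, including \eqref{flow}. Chen and Huang \cite{CH} then extended the entropy method to strictly convex hypersurfaces in spheres and hyperbolic spaces of all dimensions. For speeds of degree one in hyperbolic space, see also \cite{LWZ}.

When the ambient curvature varies, the known results concern other speeds. Suppose that the sectional curvature is at least $-c\leq0$. Huisken \cite{Hui86} proved that mean curvature flow produces round points under a lower bound on the principal curvatures which involves $c$ and also the derivative of the ambient curvature tensor. Andrews \cite{And94} reduced the hypothesis to $\k_i>\sqrt c$ by using speeds such as the harmonic mean of the numbers $\k_i-\sqrt c$. Gulliver and Xu \cite{GX} studied the harmonic mean curvature flow in negatively curved spaces. We know of no published solution of Firey's problem outside the space forms. The entropy arguments rely on the support function of a convex body, and the cancellation in \eqref{HLWZ} relies on the ambient curvature being constant.

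\subsection{Main results}
A smooth function on a domain in $N$ is called strictly convex if its Hessian is positive definite. Convexity of the boundary of a domain always refers to the normal pointing out of the domain. Our first theorem has no pinching hypothesis on the surface, and no smallness hypothesis on the ambient curvature or its derivatives.

\begin{theo}\label{main-I}
Let $\Omega\subset N^3$ be a compact domain whose boundary is smooth and strictly convex, or empty. Let $X_0:M\to\Omega$ be a smooth strictly convex immersion. Assume that either
\begin{itemize}
\item[(i)] $\Omega$ carries a strictly convex function; or
\item[(ii)] for some $c\geq0$, the sectional curvatures of $\Omega$ are at least $-c$ and $K>c$ on $M_0$.
\end{itemize}
Then $|\k_1-\k_2|$ is uniformly bounded along the flow \eqref{flow}, and $M_t$ contracts to a round point.
\end{theo}

Case (i) covers every closed strictly convex surface in a Cartan--Hadamard $3$-manifold, or more generally in a complete simply connected $3$-manifold without focal points. There one takes a large geodesic ball and the squared distance from its centre. Case (ii) with $c=0$ covers every closed strictly convex surface in a closed $3$-manifold of nonnegative sectional curvature. For $c>0$ it asks only that the product of the principal curvatures exceed $c$, so one of them may be arbitrarily small. The inequality cannot be weakened to $K\geq c$. Indeed, a thin tube of radius $r$ about a simple closed geodesic in a hyperbolic manifold has $K=\coth r\tanh r=1$, and it collapses onto the geodesic with unit speed.

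For a surface which bounds a domain, the hypothesis in (i) is also necessary.

\begin{theo}\label{main-II}
Let $\Omega$ be a compact connected Riemannian $3$-manifold with nonempty smooth strictly convex boundary, and let $M_0$ be a component of $\partial\Omega$. The following are equivalent:
\begin{itemize}
\item[(a)] the Gauss curvature flow starting from $M_0$ contracts to a round point;
\item[(b)] $\Omega$ carries a strictly convex function.
\end{itemize}
If they hold and $p$ is the final point, then $\Omega$ is diffeomorphic to a ball, and the surfaces $M_t$ are embedded and foliate $\Omega\setminus\{p\}$.
\end{theo}

Strictly convex functions and foliations are the standing hypothesis in the work of Uhlmann and Vasy \cite{UV} on the geodesic ray transform, and of Stefanov, Uhlmann and Vasy \cite{SUV} on boundary rigidity. Criteria for their existence are discussed in \cite{PSUZ}. In dimension two such foliations can be produced by curve shortening \cite{BGL}. Theorem \ref{main-II} says that in dimension three the Gauss curvature flow finds a foliation whenever a strictly convex function exists. Combining the two theorems gives an existence criterion, which is well known when $c=0$ (see \cite{PSUZ}).

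\begin{cor}\label{cor-I}
Let $\Omega$ be as in Theorem \ref{main-II}, with sectional curvatures at least $-c\leq0$. If $\k_1\k_2>c$ on $\partial\Omega$, then $\Omega$ is a ball and carries a strictly convex function.
\end{cor}

We do not treat higher dimensions or other powers of $K$.

\subsection{Discussion on the proof}
Write $D=|\k_1-\k_2|$ and $H=\k_1+\k_2$. For $F=K$, half the logarithm of the quantity \eqref{HLWZ} is
\[
\log D+\log\frac K{K-1}=\log D+\frac1K+O(K^{-2}).
\]
In $\mathbb H^3$ the evolution of $\log D$ contains the zero order term $+H$, and the correction contributes exactly $-H$. The idea that we take from \cite{HLWZ} is to pay for the ambient curvature with such a correction, and then to check that the two gradient terms left at a maximum still have the right sign. In variable curvature no exact cancellation is available, and we use instead
\begin{equation}\label{G}
G=D\exp\Big(\frac{Be^{\psi}}K\Big)+\Lambda\phi .
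\end{equation}
Here $B$ and $\Lambda$ are large constants. The function $\psi$ is strictly convex on $\Omega$ in case (i), and is zero in case (ii). The function $\phi$ equals $1/H$ near umbilic points and vanishes where the principal curvatures are far apart.

Convex functions are a standard tool for absorbing ambient curvature (see \cite{Ger}). What matters here is the position of $\psi$ inside the correction. Adding $\psi$ directly to $\log D$ would produce an error of order $K$, whereas $e^\psi/K$ has a good zero order term at every point of large mean curvature, however small $K$ is. This term also absorbs the errors in the Codazzi equation. The last term of \eqref{G} is needed because the ambient curvature drives $D$ at a rate of order $H^2$ even at almost umbilic points.

We compute the gradient terms in \S\ref{sec:2} and prove that $G$ is bounded in \S\ref{sec:3}. In \S\ref{sec:4} we deduce the convergence by a blow-up argument and a barrier for the speed.

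\section{Evolution equations}\label{sec:2}
Throughout, $\Omega$ is a compact domain with strictly convex or empty boundary, and $M_t$ is the maximal strictly convex solution of \eqref{flow} with $M_0\subset\Omega$.

\subsection{Notations}
We write $\bn$ and $\bar R$ for the ambient connection and curvature tensor, and $g_{ij}$, $\nabla$, $h_{ij}$ for the metric, connection and second fundamental form of $M_t$. We order the principal curvatures so that $\k_1\geq\k_2$, and compute at a point in an orthonormal frame $e_1,e_2$ with $h=\operatorname{diag}(\k_1,\k_2)$. The derivative of $K$ with respect to $h$ is $\dot K=\operatorname{diag}(\k_2,\k_1)$. Set
\[
\cL=\dot K^{ij}\nabla_i\nabla_j,\qquad \cP=\frac{\partial}{\partial t}-\cL,\qquad
\langle v,w\rangle_{\cL}=\k_2v_1w_1+\k_1v_2w_2 .
\]
Let $R^\nu_{ij}=\bar R(e_i,\nu,e_j,\nu)$, with the sign chosen so that $R^\nu_{ii}$ is the sectional curvature of $e_i\wedge\nu$. For a function $f$ on $N$ we put $f_\nu=\langle\bn f,\nu\rangle$, so that on $M_t$
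\begin{equation}\label{hess}
\nabla_i\nabla_jf=\bn_i\bn_jf-f_\nu h_{ij}.
\end{equation}

\begin{lem}\label{lem-inside}
For each $t_1\in(0,T)$, the surfaces $M_t$, $t\geq t_1$, lie in a fixed compact subset of the interior of $\Omega$.
\end{lem}
\begin{proof}
Assume $\partial\Omega\neq\emptyset$, and let $d$ be the signed distance to $\partial\Omega$, negative inside. For small $\delta>0$ the level sets of $d$ in $\{|d|<\delta\}$ are strictly convex. Suppose that $\max_{M_t}d\in(-\delta,\delta)$. At a maximum point $d_\nu=\pm1$, and \eqref{hess} excludes the negative sign. So $\partial_td=-K<0$ there. Hence $\max_{M_t}d$ strictly decreases whenever it lies in $(-\delta,\delta)$.
\end{proof}

We may therefore fix a constant $C_0$, depending only on bounds for $\bar R$ and $\bn\bar R$ on $\Omega$, which is large enough for the estimates below and satisfies $|\dot K^{ij}R^\nu_{ij}|\leq C_0H$.

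\subsection{Evolution equations}
The standard variation formulas (see \cite{And94}) are
\begin{equation}\label{basic}
\partial_tg_{ij}=-2Kh_{ij},\qquad \partial_t\nu=\nabla K,\qquad
\partial_th^i_j=\nabla^i\nabla_jK+K(h^2+R^\nu)^i_j .
\end{equation}
Since $\dot K^{ij}h_{ij}=2K$ and $\dot K^{ij}(h^2)_{ij}=KH$, we obtain
\begin{align}
\cP\log K&=KH+\dot K^{ij}R^\nu_{ij}+|\nabla\log K|^2_{\cL},\label{ev-K}\\
\cP f&=Kf_\nu-\dot K^{ij}\bn_i\bn_jf\label{ev-f}
\end{align}
for every smooth function $f$ on $\Omega$. The Codazzi equation gives
\begin{equation}\label{codazzi}
|\nabla_kh_{ij}-\nabla_jh_{ik}|\leq C_0 .
\end{equation}
Simons' identity differs from its Euclidean version by terms of the form $\bar R*h+\bn\bar R$. Contracting it with $\dot K$ gives
\[
\nabla_i\nabla_jK=\cL h_{ij}+\ddot K(\nabla_ih,\nabla_jh)+KHh_{ij}-2K(h^2)_{ij}+\dot K*(\bar R*h+\bn\bar R).
\]
Now $Hh-h^2=Kg$ in dimension two. Thus \eqref{basic} becomes
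\begin{equation}\label{ev-h}
\cP h^i_j=\ddot K(\nabla^ih,\nabla_jh)+K^2\delta^i_j+E^i_j,\qquad |E|\leq C_0(H+H^2).
\end{equation}
Here $\ddot K(S,S)=2\det S$ for a symmetric matrix $S$.

\subsection{Computation of the gradient terms}
The function $D=\k_1-\k_2$ is smooth where it is positive. At such a point set
\[
y_1=\nabla_1h_{22},\qquad y_2=\nabla_2h_{11},\qquad z_1=\nabla_2h_{12},\qquad z_2=\nabla_1h_{12}.
\]
Then $|z_i-y_i|\leq C_0$ by \eqref{codazzi}, and the remaining components of $\nabla h$ are
\begin{equation}\label{comp}
\nabla_1h_{11}=y_1+\nabla_1D,\qquad \nabla_2h_{22}=y_2-\nabla_2D .
\end{equation}

\begin{pro}\label{pro-D}
There is a constant $C_1$, depending only on $C_0$, such that at points where $D\geq1$,
\begin{equation}\label{ev-D}
\cP D\leq 2y_1\nabla_1D+2y_2\nabla_2D-\frac{3\k_2}{D}y_1^2-\frac{7\k_1}{2D}y_2^2+C_1H^2\Big(1+\frac1{\k_2D}\Big).
\end{equation}
\end{pro}
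\begin{proof}
The formula for the second derivative of a simple eigenvalue gives
\[
\nabla_k\nabla_kD=\nabla_k\nabla_kh_{11}-\nabla_k\nabla_kh_{22}+\frac4D(\nabla_kh_{12})^2 .
\]
The term $K^2\delta^i_j$ in \eqref{ev-h} cancels in the difference, and so
\begin{align*}
\cP D&=2(y_1\nabla_1h_{11}-z_2^2)-2(y_2\nabla_2h_{22}-z_1^2)-\frac4D(\k_2z_2^2+\k_1z_1^2)+E^1_1-E^2_2\\
&=2y_1\nabla_1h_{11}-2y_2\nabla_2h_{22}-\frac{2H}D(z_1^2+z_2^2)+E^1_1-E^2_2 .
\end{align*}
Use \eqref{comp}, the inequality $z_i^2\geq y_i^2-2C_0|y_i|$, and $H\geq D\geq1$. This gives
\[
\cP D\leq2y_1\nabla_1D+2y_2\nabla_2D-\frac{4\k_2}Dy_1^2-\frac{4\k_1}Dy_2^2+\frac{4C_0H}D(|y_1|+|y_2|)+4C_0H^2 .
\]
Finally,
\[
4C_0H|y_1|\leq\k_2y_1^2+\frac{4C_0^2H^2}{\k_2},\qquad
4C_0H|y_2|\leq\frac{\k_1}2y_2^2+\frac{8C_0^2H^2}{\k_2},
\]
and \eqref{ev-D} follows.
\end{proof}

We also need to express $y_i$ through the gradients of $D$ and $K$. Put $p=\nabla\log D$ and $k=\nabla\log K$. Since $\nabla_iK=\k_2\nabla_ih_{11}+\k_1\nabla_ih_{22}$, the relations \eqref{comp} give
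\begin{equation}\label{y}
y_1=\frac{\k_2}H(\k_1k_1-Dp_1),\qquad y_2=\frac{\k_1}H(\k_2k_2+Dp_2).
\end{equation}

\section{Curvature pinching}\label{sec:3}
From now on we assume the hypotheses of Theorem \ref{main-I}. The alternatives (i) and (ii) enter the pinching and convergence arguments only through the next proposition.

\begin{pro}\label{pro-K}
The time $T$ is finite. There are a smooth function $\psi\geq0$ on $\Omega$ and positive constants $K_0,c_0,H_0$ such that $K\geq K_0$ on $M\times[0,T)$, and
\begin{equation}\label{super}
\cP(\log K-\psi)\geq|\nabla\log K|_{\cL}^2+c_0(1+K)H\qquad\text{wherever }H\geq H_0 .
\end{equation}
\end{pro}
\begin{proof}
(i). After scaling the given convex function and adding a constant, we have $\psi\geq0$ with $\bn^2\psi\geq(C_0+1)\bar g$. Let $b=\max_\Omega|\bn\psi|>0$. By \eqref{ev-K} and \eqref{ev-f},
\[
\cP(\log K-\psi)\geq|\nabla\log K|_{\cL}^2+(1+K)H-bK .
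\]
If $H\geq2b$, then $bK\leq KH/2$. This proves \eqref{super} with $c_0=1/2$. If $K\leq b^{-2}$, then $bK\leq\sqrt K\leq H/2$, so the right-hand side is positive. By the maximum principle, $\log K-\psi$ stays above the smaller of its initial minimum and $\log b^{-2}-\max_\Omega\psi$. This gives $K_0$.

At a maximum point of $\psi$ on $M_t$, equation \eqref{hess} gives $\psi_\nu h\geq g$, and hence $\psi_\nu\geq K^{-1/2}$. At that point $\partial_t\psi=-K\psi_\nu\leq-\sqrt{K_0}$. As $\psi$ is bounded on $\Omega$, the time $T$ is finite.

(ii). Take $\psi=0$. By \eqref{ev-K},
\[
\cP\log K\geq|\nabla\log K|^2_{\cL}+(K-c)H .
\]
Hence $K\geq K_0:=\min_{M_0}K>c$, and \eqref{super} holds with $c_0=(K_0-c)/(1+K_0)$. The minimum of $K$ is a supersolution of $K'=2K^{3/2}(K-c)$, so $T$ is finite.
\end{proof}

For a constant $B>0$ define
\[
\eta=\frac{Be^\psi}K .
\]
Then $\cP\eta=-\eta\,\cP(\log K-\psi)-\eta^{-1}|\nabla\eta|^2_{\cL}$. Since $\psi\geq0$, the inequality \eqref{super} yields
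\begin{equation}\label{ev-eta}
\cP\eta\leq-\eta|k|^2_{\cL}-\frac1\eta|\nabla\eta|^2_{\cL}-c_0BH\Big(1+\frac1K\Big)\qquad\text{wherever }H\geq H_0 .
\end{equation}

Next fix a smooth function $\chi:(0,1]\to[0,1]$ with $\chi=0$ on $(0,1/4]$ and $\chi=1$ on $[1/2,1]$, and let
\[
\phi=\frac{\chi(\k_2/\k_1)}H .
\]
This is a smooth function of the positive definite matrix $h$, homogeneous of degree $-1$, and it vanishes unless $\k_2\geq\k_1/4$. Its first and second derivatives are therefore $O(H^{-2})$ and $O(H^{-3})$. By \eqref{ev-h}, at points with $H\geq1$ we have
\begin{equation}\label{ev-phi}
|\nabla\phi|\leq CH^{-2}|\nabla h|,\qquad \cP\phi\leq\Phi+C(H^{-2}|\nabla h|^2+1),\qquad
\Phi:=K^2\Big(\frac{\partial\phi}{\partial\k_1}+\frac{\partial\phi}{\partial\k_2}\Big),
\end{equation}
with $C$ depending only on $C_0$ and $\chi$. By homogeneity $\Phi\leq C_2H^2$ for a constant $C_2>0$ depending only on $\chi$. If $\k_2\geq\k_1/2$, then $K\geq2H^2/9$, and so
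\begin{equation}\label{Phi}
\Phi=-\frac{2K^2}{H^2}\leq-\frac8{81}H^2 .
\end{equation}
We now fix the constants in \eqref{G} by
\begin{equation}\label{constants}
\Lambda=11(4C_1+2),\qquad c_0B=3(4C_1+3+\Lambda C_2).
\end{equation}

\begin{theo}\label{theo-pinch}
The function $G=e^\eta D+\Lambda\phi$ is bounded on $M\times[0,T)$. In particular $\k_1-\k_2$ is bounded.
\end{theo}
\begin{proof}
Suppose not. Then there are points $(x,t)$ with $t>0$ at which $G$ attains its maximum over $M\times[0,t]$ and is as large as we wish. Since $K\geq K_0$, the functions $\eta$ and $\phi$ are bounded. So at such a point $D$ and $H$ are as large as we wish. In particular $G$ is smooth near the point, the inequalities \eqref{ev-D}, \eqref{ev-eta} and \eqref{ev-phi} apply, and
\[
\nabla G=0,\qquad \cP G\geq0 .
\]
We derive a contradiction for large $H$. The meaning of ``large'' may depend on $B$, $\Lambda$, $\psi$ and the constants already fixed.

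\medskip
\textbf{Case 1:} $\k_2<\k_1/4$.

Here $\phi$ vanishes near the point, so $\log G=\log D+\eta$. Hence $\nabla\eta=-p$ and $\cP(\log D+\eta)\geq0$. We have $H/D\leq5/3$ and $1/\k_2\leq H/K$, so
\[
\frac{C_1H^2}D\Big(1+\frac1{\k_2D}\Big)\leq3C_1H\Big(1+\frac1K\Big).
\]
Since $\cP\log D=\cP D/D+|p|^2_{\cL}$, the inequalities \eqref{ev-D} and \eqref{ev-eta} give
\begin{equation}\label{case1}
0\leq\k_2Q_1+\k_1Q_2+(3C_1-c_0B)H\Big(1+\frac1K\Big),
\end{equation}
where
\begin{align*}
Q_1&=\frac{2y_1p_1}{\k_2}-\frac{3y_1^2}{D^2}+p_1^2-\eta k_1^2-\frac{p_1^2}\eta,\\
Q_2&=\frac{2y_2p_2}{\k_1}-\frac{7y_2^2}{2D^2}+p_2^2-\eta k_2^2-\frac{p_2^2}\eta .
\end{align*}
The last term of \eqref{case1} is negative by \eqref{constants}. It remains to show that $Q_1\leq0$ and $Q_2\leq0$.

By \eqref{y},
\[
Q_1\leq\frac{2\k_1}Hk_1p_1-\eta k_1^2-\frac{p_1^2}\eta+\Big(1-\frac{2D}H\Big)p_1^2 .
\]
The first three terms have nonpositive sum, because $\k_1\leq H$ and $2|k_1p_1|\leq\eta k_1^2+p_1^2/\eta$. The last term is nonpositive because $2D\geq H$. Thus $Q_1\leq0$.

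For $Q_2$ put $w=y_2/D$. By \eqref{y},
\[
w=\frac{\k_1}H\Big(p_2+\frac{\k_2}Dk_2\Big),\qquad
Q_2=\frac{2D}{\k_1}wp_2-\frac72w^2+p_2^2-\eta k_2^2-\frac{p_2^2}\eta .
\]
If $\eta\leq1/2$, then $2|wp_2|-\frac72w^2\leq\frac27p_2^2$ gives $Q_2\leq(\frac97-2)p_2^2\leq0$. If $\eta>1/2$, then $K\leq2B\max_\Omega e^\psi$. Hence the ratio $\k_2/\k_1=K/\k_1^2$ tends to zero as $H\to\infty$. Moreover
\[
Q_2\leq\frac{2D}{\k_1}wp_2-\frac72w^2+p_2^2-\frac12k_2^2 .
\]
The right-hand side is a quadratic form in $(p_2,k_2)$ whose coefficients depend only on $\k_2/\k_1$. As this ratio tends to zero, the form converges to $-\frac12(p_2^2+k_2^2)$. So $Q_2\leq0$ for large $H$, which contradicts \eqref{case1}.

\medskip
\textbf{Case 2:} $\k_2\geq\k_1/4$.

Let $C'$ denote constants which may depend on $B$, $\Lambda$ and $\psi$, but not on the point. Now $K\geq4H^2/25$, so $\eta\leq C'H^{-2}$ and $1\leq e^\eta\leq2$ for large $H$. Also
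\[
|\nabla\eta|=\eta|\nabla\psi-k|\leq C'H^{-2}(H^{-1}|\nabla h|+1).
\]
The condition $\nabla G=0$ reads $\nabla D=-D\nabla\eta-\Lambda e^{-\eta}\nabla\phi$, and therefore
\[
|\nabla D|\leq C'(H^{-2}|\nabla h|+H^{-1}).
\]
Write $|y|^2=y_1^2+y_2^2$. By \eqref{codazzi} and \eqref{comp} we have $|\nabla h|\leq C'(|y|+|\nabla D|+1)$. For large $H$ these inequalities imply
\begin{equation}\label{small}
|\nabla h|\leq C'(|y|+1),\qquad|\nabla D|\leq C'H^{-1}(|y|+1),\qquad|\nabla\eta|\leq C'H^{-2}(|y|+1).
\end{equation}
Since $D\leq3\k_2$, both coefficients of the squares in \eqref{ev-D} are at most $-1$. Also $\k_2D\geq1$. Thus
\[
\cP D\leq-|y|^2+C'H^{-1}(|y|^2+1)+2C_1H^2 .
\]
By \eqref{ev-eta} we have $D\cP\eta\leq-c_0BDH$, and \eqref{small} gives $|\langle\nabla D,\nabla\eta\rangle_{\cL}|\leq C'H^{-2}(|y|^2+1)$. For large $H$ it follows that
\begin{align*}
\cP(e^\eta D)&=e^\eta\big(\cP D+D\cP\eta-D|\nabla\eta|^2_{\cL}-2\langle\nabla D,\nabla\eta\rangle_{\cL}\big)\\
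&\leq-\tfrac12|y|^2+(4C_1+1)H^2-c_0BDH .
\end{align*}
By \eqref{ev-phi} and \eqref{small}, $\Lambda\cP\phi\leq\Lambda\Phi+C'(H^{-2}|y|^2+1)$. Hence, for large $H$,
\[
0\leq\cP G\leq(4C_1+2)H^2-c_0BDH+\Lambda\Phi .
\]
If $\k_2\geq\k_1/2$, the right-hand side is negative by \eqref{Phi} and the choice of $\Lambda$. If $\k_2\leq\k_1/2$, then $D\geq H/3$ and $\Phi\leq C_2H^2$, so it is negative by the choice of $B$. This contradiction completes the proof.
\end{proof}

We shall use the following regularity principle. Suppose that on a time interval the principal curvatures stay in a compact subset of $(0,\infty)$, and that the ambient metric is bounded with all its derivatives in normal coordinates. Locally the flow is then a graph with bounded second derivatives, solving a uniformly parabolic equation in two space variables. Andrews' interior estimate for such equations \cite{And04} bounds the second derivatives in a H\"older norm. Schauder theory then bounds all derivatives of $h$ away from the initial time of the interval.

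\begin{cor}\label{cor-blow}
The ratio $\k_1/\k_2$ is bounded, and $K$ is unbounded on $M\times[0,T)$.
\end{cor}
\begin{proof}
The first statement follows from
\[
\frac{\k_1}{\k_2}+\frac{\k_2}{\k_1}-2=\frac{D^2}K\leq\frac{\sup D^2}{K_0}.
\]
If $K$ were bounded, the principal curvatures would stay in a compact subset of $(0,\infty)$. By the regularity principle and Lemma \ref{lem-inside}, $X(\cdot,t)$ would converge smoothly to a strictly convex immersion as $t\to T<\infty$. The flow could then be continued past $T$.
\end{proof}

\section{Convergence}\label{sec:4}
To \emph{rescale by $\lambda$} means to multiply $\bar g$ by $\lambda^2$ and time by $\lambda^3$. This preserves \eqref{flow} and divides the principal curvatures by $\lambda$. As $\lambda\to\infty$, the rescaled ambient metrics converge smoothly in normal coordinates to the Euclidean metric, uniformly for base points near $\Omega$. Let
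\[
\rho(t)=\Big(\frac{|M_t|}{4\pi}\Big)^{1/2},
\]
where $|M_t|$ is the area. This function decreases, because $\frac d{dt}|M_t|=-\int_{M_t}KH\,d\mu$.

\subsection{Contraction to a point}

\begin{lem}\label{lem-umbilic}
Let $x_j\in M$, $t_j\in[0,T)$ and $\lambda_j\to\infty$, and suppose that $K\leq C\lambda_j^2$ on $M_{t_j}$. After rescaling by $\lambda_j$, a subsequence of the pointed immersed surfaces $(M_{t_j},x_j)$ converges locally in $C^1$ to a plane or a round sphere in $\R^3$. The second fundamental forms converge weakly. If the limit is a sphere, then the whole of $M_{t_j}$ converges to it, with multiplicity one.
\end{lem}
\begin{proof}
By Theorem \ref{theo-pinch}, the rescaled surfaces have bounded second fundamental form, and its trace-free part tends to zero uniformly. They are therefore locally graphs, over discs of a fixed size, of functions $u_j$ bounded in $C^{1,1}$. A subsequence converges to a complete connected $C^{1,1}$ immersed surface in $\R^3$ (see \cite{Breuning}). The second fundamental form of a graph is affine in the Hessian of $u_j$, with coefficients which converge uniformly. So it converges weakly, and on the limit $d\nu=\k\,dX$ for some bounded function $\k$.

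In a graph parametrization $X=(z^1,z^2,u)$ this gives $d(\k\,dz^1)=d(\k\,dz^2)=0$ in the sense of distributions. Hence $\k$ is constant, and the limit covers a plane or a round sphere. These are simply connected, so the covering is trivial. The last statement follows because a sphere is compact and $M$ is connected.
\end{proof}

\begin{pro}\label{pro-upper}
There is a constant $C$ such that $K\leq C\rho(t)^{-2}$ on $M_t$ for all $t\in[0,T)$. Moreover, $\rho(t)\to0$ as $t\to T$.
\end{pro}
\begin{proof}
Let $m(t)=\max_{M\times[0,t]}K$. By Corollary \ref{cor-blow}, $m(t)\to\infty$, so it is enough to bound $m\rho^2$. Suppose that this product is unbounded. Since $\rho$ decreases, we can find $(x_j,t_j)$ such that
\[
K(x_j,t_j)=m(t_j)=:\lambda_j^2,\qquad \lambda_j\rho(t_j)\to\infty .
\]
Then $\lambda_j\to\infty$ and $t_j\to T$. Rescale by $\lambda_j$ and move $t_j$ to time $0$. For large $j$ and $t\in[-1,0]$ we have $K\leq1$ and $H\leq3$, and $D\to0$ uniformly.

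The speed and the second fundamental form are bounded. So, for a small $r>0$ independent of $j$, the flow near $(x_j,0)$ is a graph over a cylinder $Q_r=B_r\times[-r^2,0]$ in normal coordinates, with bounded first and second spatial derivatives. In these coordinates $\cP$ has bounded coefficients, and it is uniformly parabolic on $\{K\geq1/2\}$. By \eqref{ev-K}, $\cP K$ is bounded. Thus the function $v=(K-\frac12)_+^3$ satisfies $\cP v\leq C$. This remains true if we replace $\cP$ by the heat operator on $\{K<1/2\}$. The local maximum principle of Krylov and Safonov (see \cite[Chapter VII]{Lieberman}) now gives
\[
\frac18=v(0,0)\leq\frac C{|Q_r|}\int_{Q_r}v+Cr^2,
\]
with $C$ independent of $j$ and of small $r$. Fix $r$ so that $Cr^2\leq1/16$. Then there are times $s_j\in[-r^2,0]$ at which $\int_{B_r}H$ is bounded below by a positive constant.

Apply Lemma \ref{lem-umbilic} at the times $s_j$, with base points over the centre of $B_r$. By the weak convergence of $H$, the limit is not a plane. Hence it is a sphere, and the rescaled areas at the times $s_j$ are bounded along a subsequence. The areas at time $0$ are no larger. This contradicts $\lambda_j\rho(t_j)\to\infty$.
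\end{proof}

We can now apply Lemma \ref{lem-umbilic} to any sequence $t_j\to T$, with $\lambda_j=1/\rho(t_j)$. The rescaled surfaces have area $4\pi$, so the limit is a sphere of radius one. Consequently there are points $p(t)$ such that
\begin{equation}\label{C1}
\rho(t)^{-1}\exp_{p(t)}^{-1}(M_t)\longrightarrow\mathbb S^2\quad\text{in }C^1\text{ as }t\to T .
\end{equation}
Since $h>0$, the normals $\nu$ converge to the outward normal of $\mathbb S^2$.

Fix $t_0$ near $T$, and let $r$ be the distance from $p(t_0)$. Below, $o(1)$ denotes quantities which tend to zero as $t_0\to T$. On the ball $\{r\leq2\rho(t_0)\}$ we have $\bn^2(r^2/2)=(1+o(1))\bar g$. So \eqref{hess} shows that at a maximum point of $r$ on $M_t$ we have $r_\nu=1$ and $\k_i\geq(1-o(1))/r$. It follows that
\begin{equation}\label{outer}
\max_{M_t}r^3\leq(1+o(1))\rho(t_0)^3-(3-o(1))(t-t_0),\qquad t_0\leq t<T .
\end{equation}
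In particular, all later surfaces lie in the ball of radius $2\rho(t_0)$ about $p(t_0)$. As $\rho(t_0)\to0$, the maps $X(\cdot,t)$ converge uniformly to a point $p$.

\subsection{Convergence of the rescaled solution}
The rescaled equation could still degenerate at points where $\rho^2K$ is small. We exclude this with a barrier which, in Euclidean space, goes back to Smoczyk \cite{Smoczyk}; see also \cite{AM}.

\begin{lem}\label{lem-smooth}
The convergence in \eqref{C1} holds in $C^\infty$.
\end{lem}
\begin{proof}
Rescale by $1/\rho(t_0)$ and move $t_0$ to time $0$. By Proposition \ref{pro-upper} and Corollary \ref{cor-blow}, we have $KH\leq C\rho^{-3}$, and hence $(\rho^3)'\geq-C$. Since $\rho$ tends to zero at the final time, there is $\delta\in(0,1/6)$, independent of $t_0$, such that the rescaled flow exists on $[0,\delta]$ and satisfies $\rho\geq1/2$ there. The principal curvatures are then bounded on $[0,\delta]$.

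Let $f=r^2/2$ and $s=f_\nu$. In the rescaled metric, on $\{r\leq2\}$, we have $\bn^2f=\bar g+o(1)$, $\bn^3f=o(1)$ and $\bar R=o(1)$. By \eqref{basic},
\[
\partial_ts=-K+\langle\nabla f,\nabla K\rangle+o(1).
\]
Differentiating $\nabla_is=\bn^2f(e_i,\nu)+h_{ik}\nabla_kf$ and using the Codazzi equation gives
\[
\cL s=2K+\langle\nabla f,\nabla K\rangle-KHs+o(1).
\]
Also $\cP K=K^2H+o(1)$ by \eqref{ev-K}. Hence
\[
\cP(s+3tK)=KH(s+3tK)+o(1).
\]
At $t=0$ we have $s\geq1-o(1)$ by \eqref{C1}. The maximum principle gives $s+3tK\geq1-o(1)$ on $[0,\delta]$. On the other hand, \eqref{outer} gives
\[
s\leq r\leq(1-3t)^{1/3}+o(1)\leq1-t+o(1).
\]
Therefore $3tK\geq t-o(1)$, and $K\geq1/4$ on $[\delta/2,\delta]$ when $t_0$ is close to $T$. The regularity principle now bounds all derivatives of $h$ at the rescaled time $\delta$, independently of $t_0$.

In the original variables this time is $t=t_0+\delta\rho(t_0)^3<T$, and $\rho(t_0)/2\leq\rho(t)\leq\rho(t_0)$. By continuity, every $t$ close to $T$ has this form with $t_0$ close to $T$. So the surfaces in \eqref{C1} satisfy uniform estimates of all orders, and they converge smoothly.
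\end{proof}

\begin{proof}[Proof of Theorem \ref{main-I}]
Proposition \ref{pro-K} gives $T<\infty$, and Theorem \ref{theo-pinch} gives the bound on $\k_1-\k_2$. We have also shown that $X(\cdot,t)\to p$ uniformly. By Lemma \ref{lem-smooth},
\[
8\pi\rho\rho'=-\int_{M_t}KH\,d\mu=-\frac{8\pi+o(1)}{\rho}.
\]
Hence $\rho(t)^3=(3+o(1))(T-t)$. Letting $t\to T$ in \eqref{outer}, we find that the distance from $p$ to $p(t_0)$ is $o(\rho(t_0))$. We may therefore replace $p(t)$ by $p$, and $\rho(t)$ by $(3(T-t))^{1/3}$, in the smooth convergence \eqref{C1}. Thus $p$ is a round point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-II}]
Regard $\Omega$ as a domain in a slightly larger manifold. By Theorem \ref{main-I}(i), (b) implies (a). Now assume (a). Since $K>0$, the map $X:M\times[0,T)\to\Omega$ is a local diffeomorphism.

We first show that $X$ is injective. Otherwise there is a first time $t_1>0$ at which $X(x,t_1)=X(x',t)$ for some $(x',t)\neq(x,t_1)$ with $t\leq t_1$. Lemma \ref{lem-inside} excludes $t=0$. If $0<t<t_1$, then the openness of $X$ at $(x',t)$ gives an earlier coincidence. So $t=t_1$. The regions swept out just before time $t_1$ by small neighbourhoods of $x$ and $x'$ are disjoint. Hence the two sheets are tangent and have opposite normals. In normal coordinates with third axis along $\nu(x,t_1)$, one region lies above a strictly concave graph and the other lies below a strictly convex graph. Both graphs are tangent to the horizontal plane at the origin, so the regions overlap. This is a contradiction.

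By Lemma \ref{lem-inside}, $p$ is an interior point of $\Omega$. For $t$ near $T$ the surfaces $M_t$ are disjoint small spheres enclosing $p$, and they fill a punctured neighbourhood of $p$. Since $X$ is open and injective, $p$ lies on no $M_t$. The set $X(M\times[0,T))\cup\{p\}$ is compact and open in $\Omega$, so it equals $\Omega$. This gives the foliation. For $t$ near $T$, the domain $\Omega_t$ enclosed by $M_t$ is a smooth ball, and $\Omega$ is obtained from it by attaching a collar. So $\Omega$ is a ball.

It remains to construct a convex function; this step is standard (compare \cite{PSUZ}). Define $u$ on $\Omega\setminus\{p\}$ by $u=t$ on $M_t$. Then $\bn u=-\nu/K$, and $-\bn^2u=h/K$ on $TM_t$. Choose $t_1<t_2<t_3<T$ such that $f_0=\operatorname{dist}(p,\cdot)^2$ is smooth and strictly convex on $\Omega_{t_1}$. For large $A$, the function $f_1=e^{A(t_2-u)}-1$ has Hessian
\[
Ae^{A(t_2-u)}(A\,du\otimes du-\bn^2u)>0
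\]
on the compact set $\{u\leq t_3\}$. It is positive on $M_{t_1}$ and negative on $M_{t_3}$. Choose $\varepsilon>0$ with $\varepsilon f_0<f_1$ on $M_{t_1}$. Use $f_1$ outside $\Omega_{t_1}$, use $\varepsilon f_0$ on $\Omega_{t_3}$, and use a regularized maximum of the two in between. A regularized maximum is a smooth convex function of its two arguments, whose partial derivatives are nonnegative and sum to one. The resulting function is therefore smooth and strictly convex on $\Omega$. This proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-I}]
By Theorem \ref{main-I}(ii), a component of $\partial\Omega$ contracts to a round point. Now apply Theorem \ref{main-II}.
\end{proof}

\end{document}
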